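# The cubic moment of Fourier coefficients of Siegel cusp forms of integral and half-integral weight, and applications

Claude

*Autonomous unpublished manuscript*

**Abstract.** Resnikoff and Saldaña conjectured that the Fourier coefficients of a Siegel cusp form of degree $n$ and weight $k$ are at most about $(\det T)^{k/2-(n+1)/4}$. This is true in mean square, but fails for individual coefficients. We prove that it holds in cubic mean, up to a loss of $\sqrt{n\log n}+8$ in the exponent, for every cusp form of integral or half-integral weight and arbitrary level. Next, we prove the corresponding fourth moment bound for the Petersson norms of Fourier–Jacobi coefficients whose index has size at most $2n/3$. We deduce a density theorem for large coefficients, a pointwise saving of $(1/12-o(1))n$ over Hecke's exponent, and a lower bound for the first absolute moment. Finally, we observe that in the cubic mean bound the exponent $3$ cannot be replaced by any number greater than $4$.

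## §0. Introduction

When one counts representations of one quadratic form by another, the error terms involve Fourier coefficients of Siegel cusp forms, and so one wants to know how large these coefficients are. Let
$$f(Z)=\sum_{T>0}c(T)\,\mathrm e\{TZ/N\},\qquad \mathrm e\{*\}=\exp(\pi i\,\mathrm{Tr}(*)),$$
be a cusp form of degree $n$ and weight $k\in\frac12\mathbb Z$. Hecke's argument gives $c(T)\ll(\det T)^{k/2}$. Set
$$\widetilde c(T)=c(T)(\det T)^{(n+1)/4-k/2}.$$
There are about $x^{(n+1)/2}$ classes of $T$ with $\det T\le x$, and by the Rankin–Selberg method $\widetilde c(T)$ has size $1$ in mean square ([2], [9]). Resnikoff and Saldaña [12] conjectured that $\widetilde c(T)\ll(\det T)^\varepsilon$. There are counterexamples (see [2], [10]), so the question becomes how many coefficients can be large, and how large they can be.

In degree $2$, Wang and Yi [15] have recently saved $5/12$ over Hecke's exponent. In large degree much less is known. Böcherer and Kohnen [1] save about $2/(3n)$, and Bringmann [3] treats small weights, whereas the conjectured saving is $(n+1)/4$. Ikeda and Katsurada [7] estimate the coefficients of Ikeda lifts from their explicit formula. For Hecke eigenvalues, Duke, Howe and Li [5] obtain a fixed proportion of the conjectured saving by representation theory, but for $n>1$ the eigenvalues do not control the general Fourier coefficient. In the other direction, Walling [14] converts bounds on Fourier coefficients into bounds on eigenvalues in half-integral weight. Fourth moments are accessible in degree $1$ through $L$-functions (see, for instance, [8]). In large degree we know of no general bound for a moment beyond the second, other than what follows from the mean square and a pointwise bound.

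Here we prove such a bound. Throughout, set
$$E=E_n=\sqrt{n\log n}+8.$$
Our main result (Theorem 4.2) is that every cusp form satisfies
$$\sum_{\mathrm{cls}\,T,\ \det T\le x}|\widetilde c(T)|^3\ll x^{(n+1)/2+E+\varepsilon}.$$
The Resnikoff–Saldaña conjecture would give this with $0$ in place of $E$, and the earlier results give it with about $n/4$ in place of $E$. We prove the same bound for the norms of Fourier–Jacobi coefficients, and we reach their fourth moment when the index has size at most $2n/3$ (Theorem 4.3).

Several applications follow. The proportion of classes with $|\widetilde c(T)|\ge x^\theta$ is $O(x^{-3\theta+E+\varepsilon})$, and
$$c(T)\ll(\det T)^{k/2-(n+1)/12+E/3+\varepsilon}$$
for every $T$ (Theorem 5.1). In level one, we locate the abscissa of absolute convergence of the Koecher–Maass series to within $E$ (Theorem 5.2). Finally, theta series of half-integral weight show that no moment beyond the fourth can behave in this way, and that the pointwise saving cannot exceed $(n+2)/8$ in odd degree (Proposition 6.1). Thus our saving has the right order of magnitude. We do not decide what happens between the third and fourth moments. Also, these are results about large degree: with our unoptimised constants, they improve on the earlier ones for $n\ge140$.

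The proof uses neither Poincaré series nor Kloosterman sums. We attach a mass to each lattice $M$ of rank $j\le n$, namely the normalised square norm of the $M$th Fourier–Jacobi coefficient. An unfolding like those in [11], [16] and [1] shows that this mass is essentially the average of the masses of the rank $j+1$ lattices containing $M$. Now take a family of rank $j$ lattices of large mass. If their extensions are mostly distinct, then the moment in rank $j+1$ is much larger than the moment in rank $j$. If many of them lie in a common lattice, then two are nearly parallel there, and their intersection has small determinant. This gives a strict convexity relation among the moments in ranks $j-1$, $j$ and $j+1$, which cannot persist over many ranks. Trading a common superlattice for a common sublattice is the familiar commutation of "up" and "down" operators (compare [13]). What makes it effective here is the drop in the determinant.

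## §1. Preliminaries

We fix $n\ge2$ and a nonzero cusp form $f$ of degree $n$ and weight $k\in\frac12\mathbb Z$ for a congruence subgroup. We allow a Dirichlet character, and use the theta multiplier when $k\notin\mathbb Z$. Forms of weight less than $n/2$ are singular [6], so $k\ge n/2$. Implied constants may depend on $f$ and $\varepsilon$. We write $M[G]={}^tGMG$, and $\mathcal H_b$ for Siegel's upper half-space of degree $b$.

**Lattices.** We identify a positive definite lattice with its Gram matrix, and write $L^\#$ for the dual of $L$. Lattices denoted $W,M,T$ have integral Gram matrices. We use the following standard facts (see [4]).

- A lattice $L$ of rank $m$ has a primitive vector $y$ with $|y|^2\ll(\det L)^{1/m}$.
- If every nonzero vector of $L^\#$ has squared length at least $1/\rho$, then by transference
$$\#\{y\in L:\ |y|^2\le r\}\ll r^{m/2}(\det L)^{-1/2}\qquad(r\ge\rho).\tag{1.1}$$
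- If $W$ is a primitive sublattice of $T$, with annihilator $W^0\subseteq T^\#$, then
$$\det W=\det T\cdot\det W^0.\tag{1.2}$$

There are $O(x^{(j+1)/2+\varepsilon})$ classes of integral lattices of rank $j$ and determinant at most $x$. Indeed, a reduced matrix has diagonal $m_1\le\dots\le m_j$ with $\prod m_i\ll x$, and there are $O(\prod m_i^{j-i})=O(x^{(j-1)/2})$ reduced matrices with a given diagonal.

**Definitions.** A *hyperplane* of $T$ is a primitive sublattice $H$ of corank $1$. Hyperplanes correspond to primitive vectors $\pm y\in T^\#$, and $\det H=|y|^2\det T$.

For $M$ of rank $j$, an *extension* of $M$ is a positive definite integral matrix
$$M'=\begin{pmatrix}M&r\\{}^tr&t\end{pmatrix}$$
of size $j+1$, taken modulo the substitutions $(r,t)\mapsto(r+M\ell,\ t+2\,{}^tr\ell+M[\ell])$ with $\ell\in\mathbb Z^j$. We set
$$X(M')=t-M^{-1}[r]=\det M'/\det M.$$

At most $(X+1)\det M$ extensions have $X(M')\le X$. An extension is the same as an isometry class of triples consisting of a lattice $T$, an isometry of $M$ onto a hyperplane of $T$, and a generator of the quotient. Orthogonal groups of lattices of rank at most $n$ have bounded order. Hence *the number of extensions of $M$ isometric to $T$, and the number of hyperplanes of $T$ isometric to $M$, agree up to bounded factors.*

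**Symplectic lattices.** For $\omega=u+iv\in\mathcal H_b$, let $\Lambda_\omega$ be $\mathbb Z^{2b}$ with its standard symplectic form and the quadratic form
$$q(c,d)=v[c]+v^{-1}[uc+d].$$
This lattice has determinant $1$ and is isometric to its dual, and $\langle x,x'\rangle^2\le q(x)q(x')$. We regard the points of $Sp_b(\mathbb Z)\backslash\mathcal H_b$ as lattices of this kind. If $e\in\Lambda$ is primitive, then $e^\perp/\mathbb Ze$ with the quotient metric is such a lattice of rank $2b-2$. Here $e^\perp$ is the symplectic complement. Set
$$\mathrm{ht}(\Lambda)=\max\Big(1,\ \max_{x\ne0}1/q(x)\Big),$$
with $\mathrm{ht}=1$ when $b=0$.

**Lemma 1.1.** *Let $\Lambda$ have rank $2b\ge2$, and let $R,Y\ge1$. The number of primitive $e\in\Lambda$ with $R\le q(e)\le2R$ and $\mathrm{ht}(e^\perp/\mathbb Ze)<2Y$ is $O((RY)^b)$.*

*Proof.* Suppose there is such an $e$, and take $0\ne x\in\Lambda$. If $\langle x,e\rangle\ne0$, then $q(x)\ge1/(2R)$. If $x\in e^\perp\smallsetminus\mathbb Ze$, then $q(x)\ge1/(2Y)$. If $x\in\mathbb Ze$, then $q(x)\ge1$. Now apply (1.1) with $r=\rho=2RY$. $\square$

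**The mass of a lattice.** Let $F$ be the vector whose components are the transforms of $f$ by a set of coset representatives for its congruence subgroup in $Sp_n(\mathbb Z)$, one component being $f$. For $\gamma=\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)\in Sp_n(\mathbb Z)$, we have
$$\det(CZ+D)^{-k}F(\gamma Z)=U_\gamma F(Z)\tag{1.3}$$
with $U_\gamma$ a constant unitary matrix. Enlarging $N$ only rescales the indices $T$, so we may assume that
$$F(Z)=\sum_{T>0}\mathbf c(T)\,\mathrm e\{TZ/N\}$$
with $T$ integral. By (1.3), $\|\mathbf c(T)\|$ depends only on the class of $T$. Since $|c(T)|\le\|\mathbf c(T)\|$, our upper bounds for sums over classes hold for any choice of representatives.

Take $M$ of rank $j$ with $1\le j\le n$, and set $b=n-j$. Let $F_M$ be the part of the Fourier series of $F$ in which the upper left block of $T$ is $M$. Write
$$Z=\begin{pmatrix}\tau&z\\{}^tz&\omega\end{pmatrix},\qquad z=\lambda\omega+\mu,\qquad P=\operatorname{Im}\tau-\lambda v\,{}^t\lambda,$$
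where $\omega=u+iv\in\mathcal H_b$ and $\lambda,\mu\in\mathbb R^{j,b}$. Then
$$(\det\operatorname{Im}Z)^k\|F_M(Z)\|^2=(\det P)^ke^{-2\pi\mathrm{Tr}(MP)/N}\,\psi_M(\lambda,\mu,\omega)\tag{1.4}$$
for a function $\psi_M$ that does not depend on $\tau$.

The integral Jacobi group commutes with real translations of $\tau$ and preserves $P$. Hence (1.3) holds for $F_M$ when $\gamma$ lies in this group. It follows that $\psi_M$ has period $1$ in each entry of $\lambda$ and $\mu$, and that
$$\Phi_M(\omega)=\int_{\lambda,\mu\bmod1}\psi_M(\lambda,\mu,\omega)\,d\lambda\,d\mu$$
is invariant under $Sp_b(\mathbb Z)$. By (1.3), $\Phi_M$ depends only on the class of $M$.

**Definition.** With $d\omega$ the invariant measure, let $\nu_M$ be the measure
$$(\det M)^{(j+1)/2-k}\,\Phi_M(\omega)\,d\omega$$
on $Sp_b(\mathbb Z)\backslash\mathcal H_b$. The *mass* $\nu(M)$ is its total measure. For $Y=1,2,4,\dots$, let $\nu_Y(M)$ be the measure of the set where $Y\le\mathrm{ht}<2Y$.

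Thus $\nu(M)=(\det M)^{(j+1)/2-k}\|\phi_M\|^2$, where $\|\phi_M\|$ is the Petersson norm of the $M$th Fourier–Jacobi coefficient of $F$. In rank $n$ we have
$$\nu(T)=(\det T)^{(n+1)/2-k}\|\mathbf c(T)\|^2\ge|\widetilde c(T)|^2.$$
Since $F$ is cuspidal, the left side of (1.4) is bounded uniformly in $M$ and $Z$. Taking $P=M^{-1}$ gives Hecke's bound
$$\nu(M)\ll(\det M)^{(j+1)/2}.\tag{1.5}$$

## §2. Comparing Fourier–Jacobi coefficients of consecutive ranks

In this section we relate the mass of a lattice to the masses of its extensions. The two inequalities of Corollary 2.2, together with (1.5), are all that we use about $f$ in §§3–4.

**Proposition 2.1.** *Let $M$ have rank $j$ with $1\le j<n$, and set $b=n-j$ and $\kappa=k-j/2$. For any measurable $g\ge0$ on $\mathbb R_{>0}\times(Sp_{b-1}(\mathbb Z)\backslash\mathcal H_{b-1})$, we have*
$$\int\sum_{e\in\Lambda\ \mathrm{primitive}}g\big(q(e)^{-1},e^\perp/\mathbb Ze\big)\,d\nu_M(\Lambda)
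=\frac{C}{\det M}\sum_{M'}\int\!\!\int_0^\infty g(y,\Lambda')\,y^{1-b}(Xy)^{\kappa-1}e^{-2\pi Xy/N}\,\frac{dy}{y}\,d\nu_{M'}(\Lambda').$$
*Here $M'$ runs over the extensions of $M$, $X=X(M')$, and $C>0$ depends only on $j,n,N$.*

*Proof.* Write
$$\omega=\begin{pmatrix}\omega_1&w\\{}^tw&\omega'\end{pmatrix},\qquad w=\xi\omega'+\zeta,\qquad\omega_1=x+i(y+\xi v'\,{}^t\xi),$$
where $\omega'=u'+iv'\in\mathcal H_{b-1}$ and $\xi,\zeta$ are real rows. Then $d\omega=y^{-b-1}dy\,dx\,d\xi\,d\zeta\,d\omega'$.

The vector $e=(0,e_1)\in\Lambda_\omega$ has $q(e)=1/y$ and $e^\perp/\mathbb Ze=\Lambda_{\omega'}$. Also, $Sp_b(\mathbb Z)$ is transitive on primitive vectors. Unfolding, we find that the left side is a constant multiple of
$$(\det M)^{(j+1)/2-k}\int\!\!\int_0^\infty g(y,\Lambda_{\omega'})\,I(y,\omega')\,y^{-b}\,\frac{dy}y\,d\omega',\tag{2.1}$$
where $I(y,\omega')$ is the integral of $\Phi_M(\omega)$ over $x,\xi,\zeta$ with entries in $[0,1]$.

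To compute $I$, split off first columns, writing $\lambda=(\lambda_1,\lambda_2)$ and $\mu=(\mu_1,\mu_2)$. The coordinates of $Z$ relative to its upper left block of size $j+1$ are
$$\lambda'=\begin{pmatrix}\lambda_2+\lambda_1\xi\\\xi\end{pmatrix},\qquad
\mu'=\begin{pmatrix}\mu_2+\lambda_1\zeta\\\zeta\end{pmatrix},\qquad
P'=\begin{pmatrix}P+y\lambda_1{}^t\lambda_1&y\lambda_1\\y\,{}^t\lambda_1&y\end{pmatrix}.$$
So $\det P'=y\det P$, and for $M'=\left(\begin{smallmatrix}M&r\\{}^tr&t\end{smallmatrix}\right)$ we have
$$\mathrm{Tr}(M'P')=\mathrm{Tr}(MP)+y\big(M[\lambda_1+M^{-1}r]+X\big).$$

By periodicity, we may average over $x$ and the entries of $\mu_1$ in $[0,2N]$ instead of $[0,1]$. Since $F_M=\sum_{r,t}F_{M'}$, Parseval's identity and (1.4) show that this average of $\psi_M$ is
$$y^k\sum_{r,t}e^{-2\pi y(M[\lambda_1+M^{-1}r]+X)/N}\,\psi_{M'}(\lambda',\mu',\omega').$$
Integrating over $\lambda_2,\mu_2$ and then over $\xi,\zeta$ replaces $\psi_{M'}$ by $\Phi_{M'}(\omega')$. Finally, we integrate over $\lambda_1\in[0,1]^j$ and collect the pairs $(r,t)$ giving the same extension. This produces a Gaussian integral over $\mathbb R^j$, and hence
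$$I(y,\omega')=(N/2)^{j/2}(\det M)^{-1/2}\,y^{\kappa}\sum_{M'}e^{-2\pi Xy/N}\,\Phi_{M'}(\omega').$$
Since $\Phi_{M'}\,d\omega'=(X\det M)^{\kappa-1}d\nu_{M'}$, substituting in (2.1) proves the proposition. $\square$

**Corollary 2.2.** *Set $b=n-j$.*

(a) *There is a constant $c_1>0$ such that, for $M$ of rank $j$ with $1\le j<n$,*
$$\nu_Y(M)\ll\frac{Y^{1-b}}{\det M}\sum_{M'}(XY)^{-1/2}e^{-c_1XY}\,\nu(M'),$$
*where $M'$ runs over the extensions of $M$ and $X=X(M')$.*

(b) *For $W$ of rank $j-1$ with $2\le j\le n$, and for $R\ge1$,*
$$\sum_M\nu_Y(M)\ll R\det W\cdot Y^{b+1}\,\nu(W),$$
*where $M$ runs over the extensions of $W$ with $R/2\le X(M)\le2R$.*

*Proof.* (a) If $Y\le\mathrm{ht}(\Lambda)<2Y$, then a shortest vector $e$ of $\Lambda$ satisfies $c_0Y\le1/q(e)\le2Y$, where $c_0>0$ depends only on $n$. Take $g$ to be the characteristic function of $c_0Y\le y\le2Y$, and use $\kappa\ge1/2$.

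(b) Apply the proposition to $W$, taking $g$ to be the characteristic function of the set where $1/(2R)\le y\le1/R$ and $Y\le\mathrm{ht}(\Lambda')<2Y$. By Lemma 1.1, the left side is $O((RY)^{b+1}\nu(W))$. The right side is $\gg(\det W)^{-1}R^b\sum_M\nu_Y(M)$. $\square$

## §3. A convexity relation among the moments

Fix a real number $p$ with $1\le p\le2$. For $1\le j\le n$, let $e_j=e_j(p)$ be the least number $e\ge4$ such that, for every $\varepsilon>0$,
$$\sum_{\substack{\mathrm{cls}\,M,\ \operatorname{rank}M=j\\ \det M\le x}}\nu(M)^p\ll x^{(j+1)/2+e+\varepsilon}.$$
By (1.5), we have $e_j\le\max(4,j+1)$. In particular, $e_j>4$ forces $j\ge4$.

The next result is the heart of the paper.

**Theorem 3.1.** *Suppose $j<n$ and $e_j>4$. Then there is some $h\in[0,1/2]$ such that*
$$e_j\le e_{j+1}-\tfrac12+h\tag{3.1}$$
*and, if $h>0$,*
$$2e_j\le e_{j+1}+e_{j-1}-\frac{2h}{n}\Big(e_{j-1}-\frac32\Big).\tag{3.2}$$

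*Proof.* Set $b=n-j$. Since $e_j>4$, there is a sequence of numbers $\Delta\to\infty$ along which
$$\sum_{\Delta\le\det M<2\Delta}\nu(M)^p=\Delta^{(j+1)/2+e_j+o(1)},$$
the sum being over classes of rank $j$. We write $\alpha\lesssim\beta$ to mean $\alpha\le\Delta^{o(1)}\beta$ along this sequence.

*Step 1: passing to a regular family.* The classes with $\nu(M)<\Delta$ contribute $\lesssim\Delta^{(j+1)/2+2}$, so we discard them.

Now apply Corollary 2.2(a), noting that always $X(M')\ge1/(2\Delta)$. By (1.5), the terms with $X(M')Y>\log^2\Delta$ contribute $o(1)$, even after summing over $Y$. Among the other terms, those with $\nu(M')<1/\Delta$ contribute $\lesssim\Delta^{-1/2}$. In what remains, $Y$, $X(M')$ and $\nu(M')$ each lie in one of $O(\log\Delta)$ dyadic ranges.

By the pigeonhole principle, we can therefore find numbers $Y,X,A,B,d$ and a set $\mathcal A$ of classes of rank $j$ with the following properties. Let $\mathcal B$ be the set of classes $T$ of rank $j+1$ with
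$$\Delta X\le\det T<2\Delta X,\qquad B\le\nu(T)<2B.$$
Each $M\in\mathcal A$ has $\Delta\le\det M<2\Delta$ and $A\le\nu_Y(M)<2A$, and has between $d$ and $2d$ extensions with class in $\mathcal B$. Moreover,
$$|\mathcal A|A^p\gtrsim\Delta^{(j+1)/2+e_j},\qquad A\lesssim\Delta^{-1}Y^{1/2-b}X^{-1/2}\,dB,\qquad XY\lesssim1.\tag{3.3}$$
In particular $X\lesssim1$, and hence $d\lesssim\Delta$.

By an *edge* we mean a pair $(T,H)$, where $T$ is a fixed representative of a class in $\mathcal B$, and $H$ is a hyperplane of $T$ with class in $\mathcal A$. By §1, each class in $\mathcal A$ occurs in $\asymp d$ edges.

The hyperplane $H$ of an edge corresponds to a vector $\pm y_H\in T^\#$ with $|y_H|^2\le2/X$. As $T$ is integral, (1.1) applies to $T^\#$ with $\rho=1$. So each $T$ occurs in $\lesssim X^{-(j+1)/2}\Delta^{1/2}$ edges.

Using the pigeonhole principle again, we find a number $s\ge1$ and a subset $\mathcal B'\subseteq\mathcal B$ such that each $T\in\mathcal B'$ occurs in between $s$ and $2s$ edges, and
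$$|\mathcal B'|\,s\gtrsim|\mathcal A|\,d.\tag{3.4}$$
Set $K=sX^{(j+1)/2}$, so that $K\lesssim\Delta^{1/2}$. After passing to a subsequence, we have $\max(1,K)=\Delta^{h+o(1)}$ for some $h\in[0,1/2]$.

*Step 2: comparing with rank $j+1$.* We have $|\mathcal B'|B^p\lesssim(\Delta X)^{(j+2)/2+e_{j+1}}$. By (3.3) and (3.4),
$$|\mathcal A|A^p\lesssim|\mathcal B'|B^p\cdot s\,d^{p-1}\Delta^{-p}\,Y^{p(1/2-b)}X^{-p/2}.$$
Therefore
$$\Delta^{e_j}\lesssim\Delta^{e_{j+1}-1/2}\,K\,(d/\Delta)^{p-1}\,X^{e_{j+1}+(1-p)/2}\,Y^{p(1/2-b)}.\tag{3.5}$$
The last three factors are each $\lesssim1$, which proves (3.1).

*Step 3: finding sublattices of small determinant.* From now on suppose $h>0$, so that $K$ and $s$ tend to infinity.

Take $T\in\mathcal B'$, and fix a sign for each $y_H$. These vectors lie in a cube of side $2\sqrt{2/X}$ in a Euclidean space of dimension $j+1$. Cut this cube into $\lfloor(s/2)^{1/(j+1)}\rfloor^{j+1}\le s/2$ equal subcubes. At most $s/2$ of the $y_H$ are alone in their subcube. So for at least half of the edges $(T,H)$, we can choose a second edge $(T,H')$ with
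$$|y_H-y_{H'}|^2\ll X^{-1}s^{-2/(j+1)}=K^{-2/(j+1)}.$$

Set $W=H\cap H'$ and $\iota=[T:H+H']$. In the rank $2$ lattice $T/W$, the primitive linear forms $y_H$ and $y_{H'}$ have kernels $H/W$ and $H'/W$. Hence $\iota$ is also the index of $\mathbb Zy_H+\mathbb Zy_{H'}$ in $W^0=(T/W)^\#$. By (1.2),
$$\det W\le\iota^{-2}\det T\cdot|y_H|^2\,|y_H-y_{H'}|^2\ll\iota^{-2}K^{-2/(j+1)}\Delta.$$
By (3.4), there is a power of two $R$ such that $\gtrsim|\mathcal A|d$ of these edges satisfy $\Delta/R\le\det W<2\Delta/R$. Call these edges *good*. For each of them,
$$\iota^2K^{2/(j+1)}\ll R.\tag{3.6}$$
In particular, $R\ge1$ once $\Delta$ is large.

*Step 4: counting the good edges.* Let $W$ be a class of rank $j-1$ with $\Delta/R\le\det W<2\Delta/R$. Write $a(W)$ for the number of extensions of $W$ with class in $\mathcal A$. Corollary 2.2(b) gives
$$a(W)\,A\ll\Delta\,Y^{b+1}\,\nu(W).\tag{3.7}$$

Fix a representative of $W$, and a representative of each of its extensions. Given a good edge with $H\cap H'\simeq W$, identify $H\cap H'$ with $W$ and write
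$$H=W+\mathbb Zv,\qquad H'=W+\mathbb Zv'.$$
We adjust $v$ and $v'$ modulo $W$ so that the Gram matrices of $H$ and $H'$ are among the fixed representatives.

There are $a(W)$ choices for the extension $H$. Once it is chosen, the class of $H$ is known, so there are $O(d)$ possible edges. We bound the same number in a second way.

- There are $a(W)$ choices for the extension $H'$.
- The projections of $v$ and $v'$ orthogonal to $W$ have squared length at most $2R$. So there are $O(R)$ choices for the integer $(v,v')$. This determines the lattice $H+H'$.
- Since $T/H\simeq\mathbb Z$, we have $T=H+\mathbb Z\,(v'-m)/\iota$ for some $m\in H$, and only $m$ modulo $\iota H$ matters. This gives at most $\iota^j$ choices for each $\iota$. By (3.6), there are $O(R^{(j+1)/2}/K)$ choices in all.

These data determine $(T,H)$ up to isometry, and hence determine the edge up to $O(1)$ possibilities. Set $Q=R^{(j+3)/2}/K$, so that $Q\gg1$ by (3.6). Since $1\le p\le2$, we get
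$$|\mathcal A|\,d\lesssim\sum_Wa(W)\min\big(d,\,Q\,a(W)\big)\ll d^{2-p}\,Q\sum_Wa(W)^p.$$
We now use (3.7) and the bound $\sum_W\nu(W)^p\lesssim(\Delta/R)^{j/2+e_{j-1}}$. Together with (3.3), these give
$$\Delta^{e_j}\lesssim\Delta^{e_{j-1}+1/2}\,K^{-1}\,(d/\Delta)^{1-p}\,R^{3/2-e_{j-1}}\,Y^{p(b+1)}.\tag{3.8}$$

*Step 5: combining the two bounds.* Multiplying (3.5) by (3.8), the powers of $K$ and $d/\Delta$ cancel, leaving
$$\Delta^{2e_j}\lesssim\Delta^{e_{j+1}+e_{j-1}}\,R^{3/2-e_{j-1}}\cdot X^{e_{j+1}+(1-p)/2}\,Y^{3p/2}.$$
We have $X\lesssim1/Y\le1$ and $e_{j+1}+(1-p)/2\ge7/2>3p/2$. So the product of the last two factors is $\lesssim1$. Also, $R\gtrsim\Delta^{2h/n}$ by (3.6). This proves (3.2). $\square$

## §4. The moment bounds

We now show that a large exponent $e_j$ must increase by almost $1/2$ from each rank to the next.

**Lemma 4.1.** *Suppose $1\le p\le2$ and $1\le j<n$.*

(a) *We have $e_j\le e_{j+1}$.*

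(b) *If $e_{j+1}>E$, then $e_{j+1}-e_j>\dfrac12-\dfrac1{2\sqrt n}$.*

*Proof.* Part (a) is trivial when $e_j=4$, and otherwise follows from (3.1).

For (b), set $\eta_l=\frac12-(e_{l+1}-e_l)$, so that $\eta_l\le\frac12$ by (a). Suppose $e_l>4$ and $\eta_l>0$. Then $l\ge4$, and the number $h$ of Theorem 3.1 satisfies $h\ge\eta_l>0$. Hence (3.2) gives
$$\eta_{l-1}\ge\eta_l\Big(1+\frac{2e_{l-1}-3}{n}\Big).\tag{4.1}$$
In particular $\eta_{l-1}>0$, which means that $e_{l-1}>e_l-\frac12$.

Now suppose $e=e_{j+1}>E$ and $\eta_j\ge1/(2\sqrt n)$. By induction using (4.1), for $0\le i\le\lfloor e\rfloor-1$ we have
$$e_{j-i}>e-\frac{i+1}2\ge\frac e2>4,\qquad\eta_{j-i}\ge\frac1{2\sqrt n}\Big(1+\frac{e-3}n\Big)^i.$$
(The first inequality keeps $j-i\ge4$ throughout.) Taking $i=\lfloor e\rfloor-1$, we get
$$\Big(1+\frac{e-3}n\Big)^{e-3}\le\sqrt n.$$
We know $e\le n+1$, and $\log(1+t)\ge t/2$ for $0\le t\le1$. Thus $(e-3)^2\le n\log n$, contradicting $e>E$. $\square$

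**Theorem 4.2.** *Let $f$ be a cusp form of degree $n\ge2$, of integral or half-integral weight, for a congruence subgroup. For $1\le j\le n$,*
$$\sum_{\substack{\mathrm{cls}\,M,\ \operatorname{rank}M=j\\ \det M\le x}}\nu(M)^{3/2}\ll x^{(j+1)/2+E+\varepsilon}.$$
*In particular,*
$$\sum_{\mathrm{cls}\,T,\ \det T\le x}\left|\frac{c(T)}{(\det T)^{k/2-(n+1)/4}}\right|^3\ll x^{(n+1)/2+\sqrt{n\log n}+8+\varepsilon}.$$

*Proof.* Take $p=3/2$. By Lemma 4.1(a), it suffices to show $e_n\le E$.

Let $D$ be large, and let $T$ have rank $n$ with $D\le\det T<2D$. Then $T^\#$ has a primitive vector of squared length $O(D^{-1/n})$. So $T$ is an extension of some $M$ with $\det M\ll D^{1-1/n}$.

For each such $M$, apply Corollary 2.2(b) with $j=n$, $Y=1$ and $R=D/\det M$. It shows that the extensions of $M$ with determinant in $[D,2D)$ have total mass $O(D\,\nu(M))$. Hence
$$\sum_{D\le\det T<2D}\nu(T)^{3/2}\ll D^{3/2}\sum_{\det M\ll D^{1-1/n}}\nu(M)^{3/2}\ll D^{3/2+(1-1/n)(n/2+e_{n-1})+\varepsilon}.$$

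Suppose $e_n>E$. The last bound gives
$$e_n\le\frac12+\Big(1-\frac1n\Big)e_{n-1}.$$
So $e_{n-1}>E-\frac12>\sqrt n/2$, and therefore
$$e_n-e_{n-1}\le\frac12-\frac{e_{n-1}}n<\frac12-\frac1{2\sqrt n}.$$
This contradicts Lemma 4.1(b). $\square$

For Fourier–Jacobi coefficients of smaller rank we can go further. Recall that $\nu(M)^2$ is the normalised fourth power of the Petersson norm.

**Theorem 4.3.** *With $f$ as in Theorem 4.2 and $1\le j\le n$,*
$$\sum_{\substack{\mathrm{cls}\,M,\ \operatorname{rank}M=j\\ \det M\le x}}\nu(M)^2\ll x^{(j+1)/2+\max(0,\ j/2-n/3)+2E+\varepsilon}.$$

*Proof.* Keeping a single term in Theorem 4.2 gives $\nu(T)^{1/2}\ll(\det T)^{(n+1)/6+E/3+\varepsilon}$ in rank $n$. Now take $p=2$. Combining this bound with Theorem 4.2, we get
$$e_n\le\frac{n+1}6+\frac{4E}3.$$
If $e_j\le E$, we are done. Otherwise $e_l>E$ for all $l\ge j$, and Lemma 4.1(b) gives
$$e_j\le e_n-\frac{n-j}2+\frac{\sqrt n}2\le\frac j2-\frac n3+2E.\qquad\square$$

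## §5. Bounding Fourier coefficients

We first record what the moments say about large coefficients.

**Theorem 5.1.** *Let $f$ be as in Theorem 4.2.*

(a) *For $V>0$, the number of classes of determinant at most $x$ containing a matrix $T$ with $|\widetilde c(T)|\ge V$ is $O(V^{-3}x^{(n+1)/2+E+\varepsilon})$.*

(b) *For every $T>0$,*
$$c(T)\ll(\det T)^{k/2-(n+1)/12+E/3+\varepsilon}.$$

(c) *For every $M$ of rank $j\le2n/3$,*
$$\|\phi_M\|\ll(\det M)^{k/2-(j+1)/8+E/2+\varepsilon}.$$

*Proof.* Part (a) is Chebyshev's inequality applied to Theorem 4.2. For (b) and (c), keep a single term in Theorems 4.2 and 4.3 respectively. $\square$

**Remark.** Theorem 5.1 of [14] bounds the eigenvalues of the half-integral weight Hecke operators $\widetilde T_j(p^2)$ in terms of any saving $\gamma$ over Hecke's exponent. For cusp forms, part (b) supplies every $\gamma<(n+1)/12-E/3$.

The cubic moment also gives a lower bound, since it prevents the mean square from being carried by very few classes.

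**Theorem 5.2.** *Suppose $n\ge140$, and let $f$ be a nonzero cusp form of even weight $k$ for $Sp_n(\mathbb Z)$. Let $o(T)$ be the order of the orthogonal group of $T$. The abscissa of absolute convergence $\sigma$ of the Koecher–Maass series*
$$\sum_{\mathrm{cls}\,T}\frac{c(T)}{o(T)\,(\det T)^s}$$
*satisfies*
$$\frac k2+\frac{n+1}4-E\ \le\ \sigma\ \le\ \frac k2+\frac{n+1}4.$$

*Proof.* For $m=1,2,3$, set
$$\theta_m=\limsup_{x\to\infty}\frac1{\log x}\log\sum_{\mathrm{cls}\,T,\ \det T\le x}|\widetilde c(T)|^m.$$
The Rankin series $\sum|c(T)|^2o(T)^{-1}(\det T)^{-s}$ has abscissa of convergence $k$, its rightmost pole being at $s=k$ ([9], [2]). Hence $\theta_2=(n+1)/2$.

The Cauchy–Schwarz inequality gives both $\theta_1\le(n+1)/2$ and $2\theta_2\le\theta_1+\theta_3$. By Theorem 4.2, it follows that $\theta_1\ge(n+1)/2-E>0$. Since $o(T)$ is bounded, $\sigma=\theta_1+k/2-(n+1)/4$. $\square$

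## §6. Theta series with large coefficients

We finish by showing how far these results could possibly be improved. Theta series with harmonic coefficients are a known source of counterexamples to the Resnikoff–Saldaña conjecture, an observation that goes back to Freitag. The count of neighbours in [14] gives a quick quantitative version.

**Proposition 6.1.** *For every odd $n\ge3$, there is a cusp form of degree $n$ and weight $n/2+1$ such that $|\widetilde c(T)|\gg(\det T)^{n/8}$ along a sequence of matrices $T$ with $\det T\to\infty$.*

*Proof.* Write $n=2r+1$. Fix an even positive definite lattice $L$ of rank $n$, and let $L_1,\dots,L_t$ represent the classes in its genus. For $G_0\in\mathbb Z^{n,n}$ modulo $4$, set
$$\theta_{i,G_0}(Z)=\sum_{G\equiv G_0\ (4)}\det G\cdot\mathrm e\{L_i[G]Z\}.$$
These finitely many series are modular forms of weight $n/2+1$ for a congruence subgroup [6]. Their transforms under $Sp_n(\mathbb Z)$ are linear combinations of similar series over rational translates of lattices, in which only nonsingular $G$ contribute. So they are cusp forms.

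Let $\ell$ be an odd prime not dividing the level of $L$. By Proposition 4.2(a) of [14], the number of $\ell^r$-neighbours of $L$ is
$$\ell^{r(r-1)/2}\prod_{i=1}^r(\ell^i+1)\ge\ell^{r^2}.$$
Each neighbour lies in the genus of $L$ and contains $\ell L$ with index $\ell^n$.

Map each neighbour isometrically onto some $L_i$. A fixed basis of $\ell L$ then gives a matrix $G$ with $L_i[G]=\ell^2L$ and $\det G=\pm\ell^n$, and the pair $(i,G)$ determines the neighbour. Among all solutions of $L_i[G]=\ell^2L$, the sign of $\det G$ is determined by $G$ modulo $4$. So there is no cancellation in the coefficient of $\theta_{i,G_0}$ at $T=\ell^2L$.

Hence for some fixed pair $(i,G_0)$ and infinitely many $\ell$, this coefficient is $\gg\ell^{n+r^2}$ in absolute value. Here $\det T\asymp\ell^{2n}$ and $k/2-(n+1)/4=1/4$. Therefore
$$|\widetilde c(T)|\gg\ell^{n/2+r^2}=\ell^{(n^2+1)/4}\gg(\det T)^{n/8}.\qquad\square$$

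Thus in Theorem 4.2 the exponent $3$ cannot be replaced by any fixed number greater than $4$, even if $E$ is replaced by an arbitrary function that is $o(n)$. Likewise, in odd degree $n$ the best saving over Hecke's exponent valid for all cusp forms lies between $(n+1)/12-E/3$ and $(n+2)/8$. A fourth moment bound in rank $n$ with loss $o(n)$ would close both gaps asymptotically.
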